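\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\CH}{\operatorname{CH}}

\begin{document}
\title{Rational surfaces with infinitely many $R$-equivalence classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 14J26, 14M22, 14C25}
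\keywords{$R$-equivalence, conic bundles, universal torsors.}

\begin{abstract}
We study $R$-equivalence on conic bundles over $\PP^1$. When the ground field carries a valuation and the singular fibres collide in four pairs of a suitable kind, we show that the reduction of the coordinate on the base is an invariant. We use it to construct smooth projective unirational surfaces with infinitely many $R$-equivalence classes over $\QQ(s,t)$, and with uncountably many over $\CC(s,t)$. This gives a negative answer to the finiteness question for geometrically rational surfaces over finitely generated fields. Infinitely many of the classes lie in a single class of rational equivalence.
\end{abstract}

\maketitle

\section{Introduction}
$R$-equivalence was introduced by Manin in \cite{Ma} in order to measure how far the rational points of a variety are from admitting a parametrization. For a smooth projective geometrically rational surface $X$ over a field $K$, one of the basic questions is whether the set of classes $X(K)/R$ is finite when $K$ is finitely generated. Colliot-Th\'el\`ene discusses it for rationally connected varieties, and also for function fields over $\CC$, in Question 10.12 of \cite{CT11} and in the lines that follow it. Finiteness was proved by Colliot-Th\'el\`ene and Sansuc in \cite{CS77} for tori over finitely generated fields, and by Koll\'ar in \cite{Ko99} for smooth projective separably rationally connected varieties over local fields.

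For surfaces, the descent theory of \cite{CS87} predicted a positive answer. Over a finitely generated field of characteristic zero only finitely many universal torsors over $X$ have a rational point, and these torsors were conjectured to be $K$-rational (see \cite[Section 2.8]{CS87}); each of them would then account for one class. Finiteness was obtained by descent for Ch\^atelet surfaces in \cite{CSS87} and for conic bundles with four singular fibres in \cite{CSk87}, and Tschinkel and Zhang proved the conjecture for quartic del Pezzo surfaces in \cite{TZ}. For the coarser relation of rational equivalence, finiteness over these fields holds on every geometrically rational surface with a rational point, by \cite{CT83}. In the opposite direction, Koll\'ar constructed in \cite{Ko04} smooth unirational quartic hypersurfaces over $\QQ(t)$, of any dimension at least five, with infinitely many $R$-equivalence classes. Recently Scavia, Tschinkel and Zhang showed in \cite{STZ} that a universal torsor with a rational point over a geometrically rational surface need not be retract rational. This removes the expected proof of finiteness for surfaces, but a variety that is not retract rational may well have finitely many classes. To our knowledge, no geometrically rational surface over a finitely generated field was known to have infinitely many.

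In this work we show that such surfaces exist, already among unirational conic bundles with eight singular fibres. Our main result is Theorem \ref{thm:main}. It gives an explicit surface $X$ over $k(s,t)$, containing a prescribed elliptic curve $E$ defined over $k$, on which two points of $E(k)$ are $R$-equivalent only if they are equal or opposite. For $k=\QQ$ and $E$ of positive rank, the set $X(K)/R$ is therefore infinite. In Theorem \ref{thm:fields} we obtain examples over every function field in at least two variables over an infinite field of characteristic different from two, and we show that the points can be chosen to be rationally equivalent. So they cannot be separated by the Brauer group, or by any other invariant that factors through the Chow group of zero-cycles. The method does not decide the question over number fields or over $\QQ(t)$.

The strategy is to use a valuation for which the eight singular fibres collide in four pairs, the two fibres of each pair being split by independent ramified quadratic extensions. A rational curve that joins two different residue classes of the base determines a Gauss valuation at which it crosses from one to the other. This valuation can absorb the ramification of one extension of each pair, but never of both. The four pairs then behave like four double fibres, and these leave no room for a horizontal rational curve. The use of double fibres to constrain points and curves goes back to \cite{CSS97}, and the idea of taking the points on a constant elliptic curve is borrowed from the examples of \cite{Ko04}.

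\textbf{Plan of the paper.} Section \ref{sec:prel} fixes the notation, describes the surface and states the results. Theorem \ref{thm:main} is deduced in Section \ref{sec:R} from a general criterion for conic bundles. The proof of the criterion takes two steps: Section \ref{sec:one} treats the condition that one singular fibre imposes on a rational curve, and Section \ref{sec:four} combines the conditions coming from four pairs. Section \ref{sec:chow} deals with zero-cycles and contains the proof of Theorem \ref{thm:fields}. Section \ref{sec:open} collects some questions that remain open.

\section{Preliminaries} \label{sec:prel}
All fields, including residue fields of valuations, have characteristic different from two. Two $K$-points of a variety $Y$ are directly $R$-equivalent if they are the images of $0$ and $\infty$ under a $K$-rational map $\PP^1 \dashrightarrow Y$ defined at these two points. When $Y$ is projective, such a map is a morphism. The equivalence relation generated in this way is called \textbf{$R$-equivalence}. It is preserved by morphisms and by extensions of the ground field.

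Let $v\colon K^* \to \Gamma$ be a valuation onto an ordered abelian group, of any rank. We denote by $\OO$ its valuation ring and by $\kappa$ its residue field. Every point of $\PP^1(K)$ is represented by a primitive vector of $\OO^2$, that is, a vector having a unit among its coordinates. This defines the \textbf{reduction map}
$$\red\colon \PP^1(K) \to \PP^1(\kappa).$$
Two elements $\alpha,\alpha'$ of $K^*$ will be called \textbf{independent} if the classes of $v(\alpha)$ and $v(\alpha')$ are linearly independent in the $\FF_2$-vector space $\Gamma/2\Gamma$. In particular, neither of them is a square in $K$.

By a \textbf{conic bundle} we mean a smooth projective surface $Y$ over $K$ with a morphism $\pi\colon Y \to \PP^1$ whose generic fibre is a smooth conic over $K(x)$.

\begin{definition} \label{def:mixed}
Let $\pi\colon Y \to \PP^1$ be a conic bundle over a valued field $K$. A point $p \in \PP^1(K)$ is degenerate of type $\alpha \in K^*$ if the generic fibre has an equation
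\begin{equation} \label{eq:local}
y_0^2 - a\, y_1^2 = \xi\, y_2^2, \qquad a,\xi \in K(x),
\end{equation}
where $a$ is regular at $p$ with $a(p)=\alpha$, and $\xi$ has a simple zero at $p$. A point $e \in \PP^1(\kappa)$ is mixed if it is the reduction of two degenerate points whose types are independent.
\end{definition}

We now describe the surface. It depends on the following data:
\begin{itemize}
\item a valued field $(K,v)$;
\item two independent elements $s,t \in K^*$ with $v(s)>0$ and $v(t)>0$;
\item a monic cubic polynomial $f \in \OO[x]$ whose reduction $\bar f \in \kappa[x]$ is separable.
\end{itemize}
Put
$$q_1 := s(1+tx), \qquad q_2 := t(1+sx), \qquad A := q_1(f-q_2), \qquad B := q_2(f-q_1).$$
The polynomials $A$ and $B$ have degree four. Since $s$ and $t$ are independent, they are different, and we have
\begin{equation} \label{eq:AB}
q_1-q_2 = s-t \neq 0, \qquad A-B = (s-t)f.
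\end{equation}
From now on $X$ denotes the surface
\begin{equation} \label{eq:X}
(s-t)\,w^2 = A(x)\,y^2 - B(x)\,z^2 .
\end{equation}
More precisely, we regard $A$ and $B$ as binary quartic forms, and $X$ is the double cover of $\PP^1_x \times \PP^1_{(y:z)}$ defined by \eqref{eq:X}, with branch curve of bidegree $(4,2)$. The morphism $\pi\colon X \to \PP^1$ is given by $x$, and its fibres are plane conics in the coordinates $(w:y:z)$.

\begin{proposition} \label{prop:geometry}
The surface $X$ has the following properties.
\begin{enumerate}
\item It is a geometrically rational conic bundle. The polynomial $AB$ is separable, and the singular geometric fibres are the eight fibres over its roots.
\item It is unirational over $K$.
\item The curve $\{y=z\} \subset X$ is the elliptic curve $E\colon w^2=f(x)$, and $\pi$ restricts to the function $x$ on it.
\item For every $P \in E(K)$, the points $P$ and $-P$ are $R$-equivalent on $X$.
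\end{enumerate}
\end{proposition}
\begin{proof}
The polynomials $f-q_1$ and $f-q_2$ are monic cubics in $\OO[x]$ with reduction $\bar f$. So they are separable, and their roots are integral over $\OO$. They are coprime by \eqref{eq:AB}. The roots $-1/t$ and $-1/s$ of $q_1$ and $q_2$ are distinct and not integral. Hence $AB$ has eight distinct roots, and neither quartic form vanishes at $x=\infty$. At a singular point of the branch curve, the derivatives with respect to $y$ and $z$ would give $Ay=Bz=0$, so that either $A=z=0$ or $B=y=0$. In both cases the derivative with respect to $x$ does not vanish. Thus the branch curve and $X$ are smooth. A fibre of $\pi$ is singular exactly when $AB$ vanishes, and $X$ is geometrically rational by Tsen's theorem. This proves (1).

For (2), let $C$ be the curve $a^2-b^2=s-t$, which is $K$-rational with parameter $a+b$. Map it onto $\PP^1$ by $x=(a^2-s)/(st)$. On $C$ we have $q_1=a^2$ and $q_2=b^2$, and therefore
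$$A\,b^2 - B\,a^2 = a^2b^2(f-b^2) - a^2b^2(f-a^2) = (s-t)\,a^2b^2.$$
So the generic fibre of $\pi$ has the point $(w:y:z)=(ab:b:a)$ over $K(C)$. It follows that $X$ is dominated by a surface birational to $C \times \PP^1$.

Part (3) follows from \eqref{eq:AB}. For (4), the points $P$ and $-P$ lie in the same fibre of $\pi$. A smooth conic with a rational point is isomorphic to $\PP^1$. A singular fibre is either a union of two $K$-lines, or a union of two conjugate lines, which has only one $K$-point. In each case all the $K$-points of the fibre are $R$-equivalent.
\end{proof}

\begin{example} \label{ex:standard}
Let $k$ be a field, let $f \in k[x]$ be a monic separable cubic, and let $K$ be any field with
$$k(s,t) \subseteq K \subseteq k((s))((t)).$$
For $g \in K^*$ put $v(g):=(i,j)$, where $i$ is the order of $g$ in $t$ and $j$ is the order in $s$ of the coefficient of $t^i$. This is a valuation onto $\ZZ^2$, ordered lexicographically, with residue field $k$. Since $v(s)=(0,1)$ and $v(t)=(1,0)$, all the requirements are met. For $k=\QQ$ and $f=x^3-2$ the surface is
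$$(s-t)w^2 = s(1+tx)(x^3-stx-t-2)\,y^2 - t(1+sx)(x^3-stx-s-2)\,z^2 .$$
In this case $E(\QQ)$ is infinite. Indeed, the double of $P_0=(3,5)$ has abscissa $129/100$, so $P_0$ has infinite order by the Nagell--Lutz theorem.
\end{example}

We can now state the main result.

\begin{theorem} \label{thm:main}
For the surface $X$ defined by \eqref{eq:X}, the map
$$\red \circ\, \pi\colon X(K) \to \PP^1(\kappa)$$
is constant on $R$-equivalence classes. If $\OO$ contains a field $k$ and $f \in k[x]$, then two points $P,Q \in E(k)$ are $R$-equivalent on $X$ if and only if $Q=\pm P$.

In particular, for $f=x^3-2$ the set $X(K)/R$ is infinite when $K=\QQ(s,t)$, and it is uncountable when $K$ is $\CC(s,t)$, $\CC((s,t))$ or $\CC((s))((t))$.
\end{theorem}

The second result extends this to other fields and compares $R$-equivalence with rational equivalence of zero-cycles.

\begin{theorem} \label{thm:fields}
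Let $k$ be an infinite field of characteristic different from two. Let $K$ be either a finitely generated extension of $k$ of transcendence degree at least two, or a field between $k(s,t)$ and $k((s))((t))$. Then there exist a $K$-unirational conic bundle $X$ with eight singular geometric fibres and an infinite subset $\Sigma \subset X(K)$ such that
\begin{itemize}
\item no two distinct points of $\Sigma$ are $R$-equivalent;
\item all the points of $\Sigma$ have the same class in $\CH_0(X)$.
\end{itemize}
If the characteristic is zero, there is moreover a universal torsor $\mathcal{T}$ over $X$ for which $\mathcal{T}(K)/R$ is infinite.
\end{theorem}

Theorem \ref{thm:fields} covers all the finitely generated fields of transcendence degree at least two over $\QQ$, and those of transcendence degree at least three over $\FF_p$, for $p$ odd.

\section{The set $X(K)/R$} \label{sec:R}
The proof of Theorem \ref{thm:main} uses only the position and the type of the singular fibres of $X$. We first compute the types.

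\begin{lemma} \label{lem:type}
Every root $\theta \in K$ of $AB$ is a degenerate point of type $f(\theta)$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:X} can be written in either of the forms
$$w^2 - \frac{-B}{s-t}\,z^2 = \frac{A}{s-t}\,y^2, \qquad\qquad w^2 - \frac{A}{s-t}\,y^2 = \frac{-B}{s-t}\,z^2 .$$
Suppose that $A(\theta)=0$. Since $AB$ is separable, this zero is simple and $B(\theta) \neq 0$. So the first form is an equation as in \eqref{eq:local}, and $-B(\theta)/(s-t)=f(\theta)$ by \eqref{eq:AB}. If $B(\theta)=0$, one uses the second form in the same way.
\end{proof}

\begin{proposition} \label{prop:mixed}
Assume that $K$ is henselian and that $\kappa$ is separably closed. Then the three roots of $\bar f$ and the point $\infty$ are four distinct mixed points of $X$.
\end{proposition}
\begin{proof}
Let $e \in \kappa$ be a root of $\bar f$. By Hensel's lemma it lifts to a root $\theta_1 \in \OO$ of $f-q_1$ and to a root $\theta_2 \in \OO$ of $f-q_2$. By Lemma \ref{lem:type} these are degenerate points of types
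$$f(\theta_1)=s(1+t\theta_1), \qquad f(\theta_2)=t(1+s\theta_2).$$
The types have valuations $v(s)$ and $v(t)$, so they are independent.

The roots $-1/s$ and $-1/t$ of $AB$ both reduce to $\infty$. As $f$ is a monic cubic with coefficients in $\OO$, their types $f(-1/s)$ and $f(-1/t)$ have valuations $-3v(s)$ and $-3v(t)$. These types are independent as well.
\end{proof}

The other ingredient is the following criterion, which is proved in Sections \ref{sec:one} and \ref{sec:four}.

\begin{proposition} \label{prop:criterion}
Let $\pi\colon Y \to \PP^1$ be a conic bundle over a valued field $K$, with at least four mixed points. Then any two $R$-equivalent points of $Y(K)$ have the same image under $\red \circ\, \pi$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Extend $v$ to a separable closure of $K$, and let $K'$ be the corresponding inertia field. It is henselian, its residue field is a separable closure of $\kappa$, and its value group is still $\Gamma$ (see \cite[Chapter 5]{EP}). In particular $s$ and $t$ remain independent in $K'$. Two points that are $R$-equivalent over $K$ are $R$-equivalent over $K'$. The first assertion then follows from Propositions \ref{prop:mixed} and \ref{prop:criterion}, applied over $K'$.

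Now let $k \subset \OO$ be a field such that $f \in k[x]$. Then $k$ embeds in $\kappa$, so $\red$ is injective on $\PP^1(k)$. If $P,Q \in E(k)$ are $R$-equivalent on $X$, we get $\pi(P)=\pi(Q)$, which means $Q=\pm P$. The converse is part (4) of Proposition \ref{prop:geometry}. The last assertion follows from Example \ref{ex:standard}, because $E(\QQ)$ is infinite and $E(\CC)$ is uncountable.
\end{proof}

\section{Rational curves, case of one singular fibre} \label{sec:one}
Let $\pi\colon Y \to \PP^1$ be a conic bundle over $K$, and let $h\colon \PP^1 \to Y$ be a $K$-morphism such that $\varphi:=\pi \circ h$ is not constant. We denote by $\tau$ the coordinate on the source and we write
$$\varphi=(N:D), \qquad N,D \in K[\tau] \text{ coprime}.$$
For a point $p=(p_0:p_1)$ of $\PP^1(K)$, the fibre of $\varphi$ over $p$ is cut out on the affine line by the non-zero polynomial
$$L_p := p_1N-p_0D .$$
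The next statement is the usual norm condition from descent on conic bundles (compare \cite[Section 2.6]{CS87}). We prove it in the form that we need.

\begin{proposition} \label{prop:norm}
Let $p$ be a degenerate point of type $\alpha$, where $\alpha$ is not a square in $K$. Then there exist $c \in K^*$ and $U,V \in K[\tau]$ such that
$$L_p = c\,(U^2-\alpha V^2).$$
\end{proposition}
\begin{proof}
Let $g$ be a monic irreducible factor of $L_p$ of odd multiplicity $m$, and put $K_g:=K[\tau]/(g)$. We claim that $\alpha$ is a square in $K_g$.

Let $a$ and $\xi$ be as in \eqref{eq:local}. The morphism $\varphi$ sends the closed point $\{g=0\}$ to $p$. Hence $\varphi^*a$ is a unit at $g$, with residue $\alpha$. If $p'$ is another $K$-point of $\PP^1$, then $L_p/L_{p'}$ is the pull-back of a uniformizer at $p$, and $g$ does not divide $L_{p'}$ because $N$ and $D$ are coprime. So $\ord_g(\varphi^*\xi)=m$. The morphism $h$ provides a non-zero solution in $K(\tau)$ of
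$$y_0^2-(\varphi^*a)\,y_1^2=(\varphi^*\xi)\,y_2^2,$$
and necessarily $(y_0,y_1) \neq (0,0)$. If $\alpha$ were not a square in $K_g$, the left hand side would be non-zero, of even order $2\min(\ord_g y_0,\ord_g y_1)$. The right hand side is either zero or of odd order. This proves the claim.

Thus $K_g$ contains the quadratic extension $K(\sqrt{\alpha})$. The class of $\tau$ in $K_g$ has a minimal polynomial $g_1$ over $K(\sqrt\alpha)$, of degree $\frac12\deg g$, and $g$ is the product of $g_1$ and its conjugate. So every monic irreducible factor of $L_p$ of odd multiplicity is a norm from $K(\sqrt\alpha)[\tau]$ to $K[\tau]$. Squares are norms too. It follows that $L_p$ is a constant multiple of the norm of some polynomial $U+\sqrt{\alpha}\,V$.
\end{proof}

\section{Rational curves, case of four pairs of singular fibres} \label{sec:four}
In this section we prove Proposition \ref{prop:criterion}. The existence of a mixed point implies $\Gamma \neq 0$, and we assume this throughout. Extend $v$ to an algebraic closure $\bar K$ of $K$. The value group of $\bar K$ is the divisible ordered group $\Gamma_\QQ:=\Gamma \otimes \QQ$, and its residue field $\bar\kappa$ is algebraically closed.

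Fix $r \in \Gamma_\QQ$ and put $\Gamma_r:=\Gamma+\ZZ r$. The \textbf{Gauss valuation} of a non-zero polynomial $G=\sum c_i\tau^i \in K[\tau]$ is
$$v_r(G):=\min_{c_i \neq 0}\,\bigl(v(c_i)+ir\bigr) \in \Gamma_r .$$
Choose $\rho \in \bar K$ with $v(\rho)=r$. The \textbf{initial form} $\ini_r(G) \in \bar\kappa[\tau]$ is the reduction of $G(\rho\tau)/c$, where $c \in \bar K$ is any element of valuation $v_r(G)$. It is a non-zero polynomial, well defined up to a non-zero constant once $\rho$ is fixed. The following properties are immediate, the equalities between initial forms being understood up to constants.
\begin{enumerate}
\item[(a)] One has $v_r(GH)=v_r(G)+v_r(H)$ and $\ini_r(GH)=\ini_r(G)\ini_r(H)$.
\item[(b)] If $v_r(G)<v_r(H)$, then $\ini_r(G+H)=\ini_r(G)$.
\item[(c)] The order of $\ini_r(G)$ at $\tau=0$ is the least index $i$ at which the minimum is attained. This is also the slope of the piecewise affine function $r' \mapsto v_{r'}(G)$ immediately to the right of $r$.
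\end{enumerate}

The first lemma finds the value of $r$ at which a rational function passes from the residue class of $0$ to that of $\infty$.

\begin{lemma} \label{lem:radius}
Let $N,D \in K[\tau]$ be non-zero polynomials with $\ord_0 N>\ord_0 D$ and $\deg N>\deg D$. Then there exists $r \in \Gamma_\QQ$ such that $v_r(N)=v_r(D)$ and such that $\ini_r(N)$ and $\ini_r(D)$ are not proportional.
\end{lemma}
\begin{proof}
Put $\delta(r):=v_r(N)-v_r(D)$. Finitely many points cut $\Gamma_\QQ$ into closed intervals, on each of which $\delta(r)=\gamma+jr$ for some $\gamma \in \Gamma$ and $j \in \ZZ$. On the leftmost interval $j=\deg N-\deg D$, and on the rightmost one $j=\ord_0N-\ord_0D$. Both slopes are positive, so the set $S:=\{\delta \leq 0\}$ is non-empty and bounded above. Since $\Gamma_\QQ$ is divisible, $S$ is a finite union of closed intervals with endpoints in $\Gamma_\QQ \cup \{-\infty\}$. Hence it has a largest element $r$.

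Choose $r'>r$ such that $\delta$ is affine on $[r,r']$, say of slope $j$. We have $\delta(r) \leq 0$, while $\delta>0$ on $(r,r']$. So $j>0$. Moreover $\delta(r)=0$, because otherwise $\delta$ would vanish at the point $r-\delta(r)/j$ of $(r,r')$. By property (c),
$$\ord_0 \ini_r(N)-\ord_0 \ini_r(D)=j>0,$$
and the two initial forms are not proportional.
\end{proof}

We have no control on the denominator of $r$, so the value of a given element of $K$ may become divisible by two in $\Gamma_r$. The next lemma is the reason for asking that two fibres lie over each mixed point.

\begin{lemma} \label{lem:survive}
Let $\alpha,\alpha' \in K^*$ be independent and let $r \in \Gamma_\QQ$. Then at least one of $v(\alpha)$ and $v(\alpha')$ does not belong to $2\Gamma_r$.
\end{lemma}
\begin{proof}
Suppose that $v(\alpha)=2\gamma$ and $v(\alpha')=2\gamma'$ with $\gamma,\gamma' \in \Gamma_r$. By independence, none of $\gamma$, $\gamma'$ and $\gamma-\gamma'$ belongs to $\Gamma$. So $\gamma$ and $\gamma'$ give two distinct elements of order two in $\Gamma_r/\Gamma$. This is impossible, because that group is cyclic, generated by the class of $r$.
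\end{proof}

\begin{lemma} \label{lem:square}
Let $G=c\,(U^2-\alpha V^2)$ be a non-zero polynomial, with $c,\alpha \in K^*$ and $U,V \in K[\tau]$. If $v(\alpha) \notin 2\Gamma_r$, then $\ini_r(G)$ is a square in $\bar\kappa[\tau]$.
\end{lemma}
\begin{proof}
Constants are squares in $\bar\kappa$, so the claim follows from (a) if $U$ or $V$ is zero. Otherwise $v_r(U^2)$ belongs to $2\Gamma_r$ and $v_r(\alpha V^2)$ does not, so these two values are different. By (a) and (b), the polynomial $\ini_r(G)$ is a constant multiple of $\ini_r(U)^2$ or of $\ini_r(V)^2$.
\end{proof}

The last lemma is the classical descent showing that an elliptic curve has no rational parametrization (see \cite[Section 2]{Re}). We recall the proof, because we have to allow a common factor.

\begin{lemma} \label{lem:fermat}
Let $n,d \in \bar\kappa[\tau]$ be linearly independent over $\bar\kappa$. Then there are at most three points $(e_0:e_1) \in \PP^1(\bar\kappa)$ for which $e_1n-e_0d$ is a square.
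\end{lemma}
\begin{proof}
Suppose that there are four, and choose a counterexample for which $m:=\max(\deg n,\deg d)$ is minimal. By linear independence, $m>0$.

Let $g$ be the greatest common divisor of $n$ and $d$. After division by $g$, the four squares become pairwise coprime. So at each root of $g$ one of these quotients does not vanish, and the root has even multiplicity in $g$. Thus $g$ is a square, and the pair $(n/g,d/g)$ is again a counterexample. By minimality, $n$ and $d$ are coprime.

A change of basis in the space spanned by $n$ and $d$ does not affect $m$. So we may assume that the four squares are $n$, $d$, $n-d$ and $n-\mu^2 d$, with $\mu \neq 0,\pm1$. Write $n=n_1^2$ and $d=d_1^2$. The polynomials $n_1$ and $d_1$ are coprime and linearly independent, and the products
$$(n_1-d_1)(n_1+d_1), \qquad (n_1-\mu d_1)(n_1+\mu d_1)$$
are squares. Since the characteristic is not two, the elements $1,-1,\mu,-\mu$ are distinct. Hence the four factors are pairwise coprime, and each of them is a square. So $(n_1,d_1)$ is a counterexample of maximal degree $m/2$, a contradiction.
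\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
It is enough to treat two directly $R$-equivalent points. Let $h\colon \PP^1 \to Y$ be a $K$-morphism, put $\varphi:=\pi\circ h$, and suppose that $\varphi(0)$ and $\varphi(\infty)$ have different reductions. Then primitive vectors representing these two points form a basis of $\OO^2$. A change of coordinates in $\mathrm{GL}_2(\OO)$ on the base commutes with reduction and preserves the hypothesis. So we may assume that $\varphi(0)=(0:1)$ and $\varphi(\infty)=(1:0)$. Writing $\varphi=(N:D)$ as in Section \ref{sec:one}, this means that
$$N(0)=0, \qquad D(0) \neq 0, \qquad \deg N>\deg D .$$

Let $r$ be given by Lemma \ref{lem:radius}, and choose $c_0 \in \bar K$ with $v(c_0)=v_r(N)=v_r(D)$. Let $n$ and $d$ be the reductions of $N(\rho\tau)/c_0$ and $D(\rho\tau)/c_0$. By the same lemma, they are linearly independent over $\bar\kappa$.

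Let $e$ be a mixed point. By Lemma \ref{lem:survive}, it is the reduction of a degenerate point $p$ whose type $\alpha$ satisfies $v(\alpha) \notin 2\Gamma_r$. In particular $\alpha$ is not a square in $K$. Represent $p$ by a primitive vector $(p_0,p_1)$, with reduction $(e_0,e_1)$. The polynomial
$$L_p(\rho\tau)/c_0 = p_1\,N(\rho\tau)/c_0-p_0\,D(\rho\tau)/c_0$$
has integral coefficients, and its reduction is $e_1n-e_0d$, which is not zero. Therefore
$$\ini_r(L_p)=e_1n-e_0d .$$
By Proposition \ref{prop:norm} and Lemma \ref{lem:square}, this polynomial is a square in $\bar\kappa[\tau]$. Since there are four distinct mixed points, we contradict Lemma \ref{lem:fermat}.
\end{proof}

\begin{remark}
The criterion does not forbid horizontal rational curves. It says that the $K$-points of such a curve all lie over one residue class of the base. For instance, on the curve $C$ used in Proposition \ref{prop:geometry} we have $v(a^2-s) \leq v(s)$ for every $a \in K$, because $v(s) \notin 2\Gamma$. So $x=(a^2-s)/(st)$ has negative valuation, and all the $K$-points of $C$ lie over the residue class of $\infty$.
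\end{remark}

\section{The group $\CH_0(X)$} \label{sec:chow}
We return to the surface \eqref{eq:X}. Rational equivalence identifies many more points of $E$ than $R$-equivalence does.

\begin{lemma} \label{lem:chow}
All the points of $2E(K)$ have the same class in $\CH_0(X)$.
\end{lemma}
\begin{proof}
Let $O$ be the origin of $E$. The map $P \mapsto [P]-[O]$ is a homomorphism from $E(K)$ to $\CH_0(E_K)$. Composing with the push-forward, we obtain a homomorphism $\chi\colon E(K) \to \CH_0(X)$. Points that are $R$-equivalent are rationally equivalent, so $\chi(P)=\chi(-P)$ by part (4) of Proposition \ref{prop:geometry}. Hence $\chi(2P)=0$.
\end{proof}

\begin{lemma} \label{lem:curve}
For every infinite field $k$ there is a monic separable cubic $f \in k[x]$ such that the curve $w^2=f(x)$ has infinitely many $k$-points.
\end{lemma}
\begin{proof}
In characteristic zero one can take $f=x^3-2$, as in Example \ref{ex:standard}. In characteristic $p$, put $g:=x^3-x$ and let $E_0$ be the curve $w^2=g(x)$ over $\FF_p$. If $k$ is algebraic over $\FF_p$, it contains arbitrarily large finite fields, and $f=g$ works by Hasse's bound. Otherwise, choose $u \in k$ transcendental over $\FF_p$ and put $f(x):=g(u)^3g(x/g(u))$. The curve $w^2=f(x)$ has the $k$-point $(u\,g(u),g(u)^2)$. Over $k(\sqrt{g(u)})$ the curve becomes isomorphic to $E_0$, and this point corresponds to $(u,\sqrt{g(u)})$. The latter has infinite order, because the torsion points of $E_0$ are algebraic over $\FF_p$.
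\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
We first need a valuation on $K$, trivial on $k$, and two independent elements of positive valuation. For a field between $k(s,t)$ and $k((s))((t))$ they are given by Example \ref{ex:standard}. Otherwise $K$ is a finite extension of a purely transcendental extension $k(t_1,\ldots,t_n)$, with $n \geq 2$. Extend to $K$ the lexicographic monomial valuation of this subfield. The value group $\Gamma$ is torsion-free and contains $\ZZ^n$ with finite index, so it is free of rank $n$. Choose $s,t \in K^*$ whose values are two members of a basis of $\Gamma$. They are independent and, after replacing each by its inverse if necessary, their values are positive.

Take $f \in k[x]$ as in Lemma \ref{lem:curve}, and let $X$ be the surface \eqref{eq:X}. By Proposition \ref{prop:geometry}, it is a $K$-unirational conic bundle with eight singular geometric fibres. The group $2E(k)$ is infinite, because multiplication by two has finite kernel. Let $\Sigma$ consist of one point from each set $\{P,-P\}$ with $P \in 2E(k)$. The two required properties follow from Theorem \ref{thm:main} and Lemma \ref{lem:chow}.

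Assume finally that the characteristic is zero, and let $T$ be the N\'eron--Severi torus of $X$. There is a universal torsor $\mathcal{T} \to X$ whose fibre over $O$ is trivial (see \cite[Section 2.3]{CS87}). The map $X(K) \to H^1(K,T)$ that sends a point to the class of its fibre depends only on the class of the point in $\CH_0(X)$ (see \cite[Proposition 12]{CS77}). So every point of $\Sigma$ lifts to $\mathcal{T}(K)$. Lifts of distinct points are not $R$-equivalent, since their images in $X$ are not.
\end{proof}

Theorem \ref{thm:main} also applies to valuations of mixed characteristic. Over $\QQ(t)$ it shows that the number of classes cannot be bounded in terms of the number of singular fibres.

\begin{proposition} \label{prop:unbounded}
For every $n \geq 1$ there is a unirational conic bundle over $\QQ(t)$, with eight singular geometric fibres, that has $n$ rational points which are rationally equivalent and pairwise not $R$-equivalent.
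\end{proposition}
\begin{proof}
Take $f=x^3-2$ and $P_0=(3,5)$. The points $2P_0,4P_0,\ldots,2nP_0$ have distinct abscissas. Choose a prime $p \geq 5$ such that these abscissas remain distinct in $\PP^1(\FF_p)$. For $g \in \QQ(t)^*$ put $v(g):=(i,j)$, where $i$ is the order of $g$ in $t$ and $j$ is the $p$-adic valuation of the coefficient of $t^i$ in its Laurent expansion. This is a valuation onto $\ZZ^2$ with residue field $\FF_p$. The elements $s:=p$ and $t$ are independent and have positive value, and $\bar f$ is separable. The claim follows from Proposition \ref{prop:geometry}, Theorem \ref{thm:main} and Lemma \ref{lem:chow}.
\end{proof}

\section{Open problems} \label{sec:open}
To produce infinitely many classes, our invariant needs both an infinite residue field and two independent elements. No valuation of $\QQ(t)$ or of a number field has both properties. The case of number fields is recorded as open in \cite{Ko04} and \cite{CT11}.
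\begin{problem}
Decide whether $X(K)/R$ is finite for every smooth projective geometrically rational surface when $K$ is a number field, or the function field of a curve over a number field.
\end{problem}
Four mixed points require eight singular fibres, so the canonical class of our surfaces has self-intersection zero. They lie just outside the range of del Pezzo surfaces.
\begin{problem}
Decide whether a del Pezzo surface, or a conic bundle with at most seven singular fibres, can have infinitely many $R$-equivalence classes over a finitely generated field or over $\CC((s))((t))$.
\end{problem}
Finally, Lemma \ref{lem:fermat} is false in characteristic two, where all the members of a pencil of polynomials can be squares.
\begin{problem}
Find an analogue of Theorem \ref{thm:fields} in characteristic two.
\end{problem}

\end{document}
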